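\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{oquestion}[theorem]{Open question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
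\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Dimers with independent random weights]{Bipartite dimer model: independent random weights and the loss of Gaussian universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study dimers with independent random edge weights on the square lattice, the hexagonal lattice, or any periodic minimal graph. The logarithms of the weights need only have finite variance and finite differential entropy $S$. We prove that the quenched surface tension $\sigma$ obeys an entropy inequality: the geometric mean of $\det D^2\sigma-\pi^2$ over all slopes is at least $e^{2S-1}$. Thus arbitrarily weak disorder destroys, at almost every slope, the Monge--Amp\`ere equation of periodic dimer models. The Gaussian scaling limit is lost as well. On a large torus, for typical fields and slopes, the winding of the height function is not asymptotically a discrete Gaussian, and the origami surfaces of the t-embeddings have no smooth space-like limit. At zero temperature the inequality shows that the surface tension of random optimal matchings has positive curvature almost everywhere.
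\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General context and basic definitions}
Let $\G$ be a $\Z^2$-periodic planar bipartite graph with all degrees at least three. We assume that $\G$ is \emph{minimal} \cite{GK}: its zig-zag paths are infinite and simple, and no two of them cross twice in the same direction. The square and hexagonal lattices are the main examples. Edges are oriented from black to white, and $\G_n:=\G/n\Z^2$ is a graph on the torus.

Fix a $\Z^2$-periodic dimer cover $\cD_0$. For a dimer cover $\cD$ of $\G_n$, the difference $\cD-\cD_0$ is a cycle. We call its homology class $W(\cD)\in\Z^2$ the \emph{winding}. Up to a rotation, it is the pair of increments of the height function around the torus. The convex hull of the possible windings is $nN$, where the \emph{Newton polygon} $N$ does not depend on $n$. Given edge weights $\chi_e>0$, write $\chi(\cD)=\prod_{e\in\cD}\chi_e$ and
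\[
Z_k:=\sum_{\cD:\,W(\cD)=k}\frac{\chi(\cD)}{\chi(\cD_0)},\qquad
F_n(x):=\log\sum_{k\in\Z^2}Z_ke^{k\cdot x},\quad x\in\R^2 .
\]
The dimer model in the \emph{magnetic field} $B\in\R^2$ gives $\cD$ a probability proportional to $\chi(\cD)e^{nB\cdot W(\cD)}$.

For periodic weights the picture is rigid. Kenyon, Okounkov and Sheffield \cite{KOS} proved that the surface tension satisfies
\begin{equation}\label{eq:KOS}
\det D^2\sigma(s)=\pi^2
\end{equation}
at every non-integer interior slope $s\in N$. This identity reflects the universal stiffness of the Gaussian Free Field (GFF) that describes the liquid phase. Convergence to the GFF is known in many planar settings, for example \cite{Ken,BLR,Huang}. On the torus the limit is the compactified GFF, whose winding has a discrete Gaussian law \cite{BdT,Dub,KSW}.

Chelkak, Laslier and Russkikh \cite{CLR1,CLR2} asked what produces this Gaussian structure and how to describe it without periodicity. They use the t-embeddings of \cite{KLRR,CLR1} and derive the GFF from the convergence of the graphs of the origami maps to a Lorentz-minimal surface in $\R^{2,2}$. Other smooth space-like limits are expected to give massive theories \cite[Section~4.2]{CLR2}.

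The simplest non-periodic weights are independent ones. Physicists place this model in the glass phase of Cardy and Ostlund \cite{CO}, however weak the disorder is \cite{ZLH}. In that phase the response to a tilt should vary from sample to sample at all scales \cite{HF}, and the height variance should grow as $\log^2$ of the distance \cite{TD}. The rigorous work known to us treats special weights. Duits and Van Peski \cite{DVP} found an exactly solvable family of Gamma weights on the Aztec diamond, computed its free energy, and proved $n^{2/3}$ fluctuations of turning points. The papers \cite{BPZ,MT} treat layered disorder, which is believed to lie in a different universality class.

We show that the identity \eqref{eq:KOS}, the Gaussian limit on the torus and the smoothness of the origami surface all fail for every independent disorder of finite variance and finite entropy.

\subsection{Random weights and the objects in the main theorems}

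\begin{assumption}[\textbf{finite entropy}]\label{ass}
The weights on $\G_n$ are $\chi_e=\chi^0_e\,e^{\xi_e}$, where $\chi^0>0$ is deterministic and $\Z^2$-periodic. The variables $\xi_e$ are i.i.d., have finite variance, and have a density $p$ with
\[
S:=-\int_\R p(t)\log p(t)\,dt>-\infty .
\]
\end{assumption}

Any bounded density of finite variance is allowed. The symbols $\P$ and $\E$ never refer to the choice of the dimer cover.

\subsubsection{Quenched surface tension}
The functions $B\mapsto n^{-2}\E F_n(nB)$ are convex, have gradients in $N$, and are bounded at $B=0$. Let $f$ be any subsequential limit, and put
\[
\sigma(s):=\sup\nolimits_B\,(s\cdot B-f(B)),\qquad s\in N .
\]
Our results hold for every such limit, so we do not need its uniqueness. By Alexandrov's theorem the Hessian $D^2\sigma$ exists almost everywhere.

\subsubsection{Discrete Gaussian laws}
For a positive definite $2\times2$ matrix $Q$ and $m\in\R^2$, let $\gamma_{Q,m}$ be the probability law on $\Z^2$ proportional to $\exp(-\frac12(k-m)\cdot Q(k-m))$. Given the weights and a compact set $\cK$ of such matrices, put
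\[
\Delta_n(B):=\inf_{Q\in\cK,\ m\in\R^2}
\big\|\,(\text{law of $W$ in the field $B$})-\gamma_{Q,m}\,\big\|_{\ell^1}.
\]
Note that $Q$ and $m$ may depend on the sample. For periodic weights, $B$ in the interior of the liquid phase and $\cK$ large enough, $\Delta_n(B)\to0$; see \cite{KSW}.

\subsubsection{Origami surfaces}
Extend the weights $n\Z^2$-periodically to $\G$. To each interior slope $s\in N$ with $ns\notin\Z^2$, the paper \cite{KLRR} attaches a periodic t-embedding $\cT_n$; we recall it in Section~\ref{sub:temb}. We scale it to have periods $1$ and $\tau_n\in\C\setminus\R$. Its origami map $\cO_n:\C\to\C$ is $1$-Lipschitz, and we normalize it by $\cO_n(0)=0$. Without disorder, $\cO_n\to0$ for almost every $s$. The graph of a $C^1$ map $\vartheta:\C\to\C$ is called \emph{space-like} in $\R^{2,2}$ if $\|D\vartheta\|<1$ everywhere.

\subsection{Main results and organization of the paper}
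Assumption~\ref{ass} is in force in all four statements below.

\begin{theorem}\label{thm:entropy}
The function $\log(\det D^2\sigma-\pi^2)$ is integrable on $N$, and
\begin{equation}\label{eq:main}
\frac1{|N|}\int_N\log\big(\det D^2\sigma(s)-\pi^2\big)\,ds\ \ge\ 2S-1 .
\end{equation}
In particular, $\det D^2\sigma>\pi^2$ at almost every slope.
\end{theorem}

For Gaussian $\xi_e$ of variance $\beta^2$, the geometric mean of $\det D^2\sigma-\pi^2$ is therefore at least $2\pi\beta^2$, whatever the graph. The estimate behind Theorem~\ref{thm:entropy} also shows that the disorder remains visible at the scale of the whole torus.

\begin{theorem}\label{thm:winding}
For every $\cK$ and every $\eta>0$ there is $\varepsilon>0$ such that
\[
\P\big[\,\Leb\{B\in\R^2:\Delta_n(B)<\varepsilon\}\le\eta\,\big]\ \to\ 1
\qquad\text{as } n\to\infty .
\]
\end{theorem}

Hence the quenched height function cannot converge to a compactified GFF for a set of fields of positive measure, even after recentering and with a renormalized stiffness.

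\begin{theorem}\label{thm:origami}
Let $s$ be uniform on $N$ and independent of the weights. Then $(\tau_n,\cO_n)$ is tight in $(\C\setminus\R)\times C(\C,\C)$. For every subsequential limit in law $(\tau,\vartheta)$, almost surely the graph of $\vartheta$ is not a $C^3$ space-like surface. In particular, it is not a space-like Lorentz-minimal surface.
\end{theorem}

The last result concerns zero temperature. Let $\sigma_\infty$ be the Legendre transform of any subsequential limit of the functions
\[
B\ \mapsto\ n^{-2}\,\E\max_{\cD}\Big[\sum_{e\in\cD}\xi_e-\sum_{e\in\cD_0}\xi_e+nB\cdot W(\cD)\Big].
\]

\begin{corollary}\label{cor:zero}
One has $|N|^{-1}\int_N\log\det D^2\sigma_\infty\,ds\ge2S-1$. In particular, $D^2\sigma_\infty$ is positive definite almost everywhere.
\end{corollary}

Positive curvature for general weight distributions is a well-known open problem for a single geodesic in first- or last-passage percolation \cite{ADH}. A version of Corollary~\ref{cor:zero} gives it, almost everywhere, for a positive density of disjoint last-passage paths; see Section~\ref{sub:paths}.

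\begin{remark}
Theorem~\ref{thm:winding} is not caused by large thermal fluctuations. The covariance matrix of $W$ given the weights is the Hessian of $B\mapsto n^{-2}F_n(nB)$. Its integral over a bounded set of fields is therefore bounded uniformly in $n$ and in the weights.
\end{remark}

\begin{remark}
Our statements concern typical slopes and fields, not a prescribed one. Theorem~\ref{thm:winding} detects non-Gaussianity through the winding and does not describe the single-valued part of the height. Theorem~\ref{thm:origami} concerns periodic rather than perfect t-embeddings. We do not prove the $\log^2$ law.
\end{remark}

The idea is the following. The amoeba of the spectral curve of $\G_n$ has about $|N|n^2$ holes, and their areas measure the failure of \eqref{eq:KOS}. Kenyon and Okounkov \cite{KO} showed that these areas are coordinates on the space of Harnack curves with given boundary. They are also the action variables of the integrable system of Goncharov and Kenyon \cite{GK}, whose Liouville measure is the Lebesgue measure on log-weights. So the weights for which many holes are small, or nearly equal to a neighbour, occupy a tiny volume. A law of finite entropy cannot concentrate there.

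Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:entropy} contains the volume estimate and the proofs of Theorem~\ref{thm:entropy} and Corollary~\ref{cor:zero}. Theorems~\ref{thm:winding} and~\ref{thm:origami} are proved in Section~\ref{sec:nongauss}. Section~\ref{sec:discussion} treats disjoint paths and lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{The spectral curve and the holes of its amoeba}
A \emph{flow} is a function on edges whose sum around each vertex vanishes. Let $[e]\in\Z^2$ record the signed crossings of an edge $e$ with the sides of a fundamental domain, so that a flow $j$ on $\G_n$ has homology class $[j]=\sum_ej(e)[e]$.

Let $K_e=\pm\chi_e$ be the weights with Kasteleyn signs. For $\lambda\in(\C^*)^2$, the matrix $K(\lambda)$ has entries $\sum_{e=(bw)}K_e\lambda^{[e]}$, with rows indexed by black vertices. We identify its column vectors $\psi$ with functions on the white vertices of $\G$ that have \emph{multipliers} $\lambda$, meaning $\psi(\cdot+n\mathbf e_i)=\lambda_i\psi$ for $i=1,2$. Row vectors $\varphi$ are functions on the black vertices with multipliers $\lambda^{-1}$. We write $\varphi K\psi$ for the function $e=(bw)\mapsto\varphi(b)K_e\psi(w)$ on the edges of $\G$.

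For a suitable choice of signs, $\det K(\lambda)$ is a monomial multiple of
\[
P(\lambda)=\sum_k(-1)^{k_1k_2+k_1+k_2}Z_k\lambda^k ,
\]
see \cite{KOS}. The \emph{spectral curve} is $\{P=0\}$, and its \emph{amoeba} is its image under $\Log\lambda=(\log|\lambda_1|,\log|\lambda_2|)$. The \emph{Ronkin function} $R(x)$ is the mean of $\log|P|$ over the torus $\Log^{-1}(x)$. It is convex. Since $P$ has degree $O(n)$ in each variable, Mahler's inequality \cite{Mah} gives
\begin{equation}\label{eq:mahler}
R\le F_n\le R+O(n).
\end{equation}
The Legendre transform $R^*$ is continuous on $nN$. Its restriction to a side of $nN$ depends only on the coefficients of $P$ on that side, as one sees by sending $x$ to infinity in the normal direction.

The Monge--Amp\`ere measure of a convex function $u$ is defined by $\MA(u)(E)=\Leb(\partial u(E))$, where $\partial u$ is the subdifferential. We always restrict it to the interior of the domain. We use three standard facts \cite{Fig,McC}:
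\begin{itemize}
\item $\MA(u)$ is weakly continuous under locally uniform convergence;
\item $\MA(u)$ and the boundary values determine a continuous convex $u$;
\item the absolutely continuous part of $\MA(u)$ has density $\det D^2u$.
\end{itemize}

Let $g\sim|N|n^2$ be the number of interior lattice points of $nN$. For each such point $k$ define the \emph{hole} $H_k:=\partial R^*(k)$, a compact convex set, and its area $A_k:=\Leb(H_k)$. Distinct holes have disjoint interiors. We write $A=(A_k)\in\R_+^g$. The spectral curve is a Harnack curve, which has the following consequences.

\begin{theorem}[\cite{KOS,MR}]\label{thm:harnack}
For all positive weights,
\begin{equation}\label{eq:MA}
\MA(R^*)=\pi^2\Leb+\sum\nolimits_kA_k\delta_k .
\end{equation}
The boundary of $H_k$ is the image under $\Log$ of a real oval of the curve, which may be reduced to a point if the curve is singular. If $t\notin\Z^2$ is an interior point of $nN$, then $\nabla R^*(t)$ is the image of two conjugate non-real smooth points $\lambda,\bar\lambda$, and
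\begin{equation}\label{eq:trace}
\tr D^2R^*(t)=\pi\,\frac{1+|r|^2}{|\Im r|},\qquad
r=\frac{\lambda_1\partial_1P(\lambda)}{\lambda_2\partial_2P(\lambda)} .
\end{equation}
\end{theorem}

Formula \eqref{eq:trace} is obtained by differentiating the local identity $\nabla R=\pm\pi^{-1}(\arg\lambda_2,-\arg\lambda_1)+\mathrm{const}$ along the curve.

We also need a bound near the boundary of $N$. Put $d(s):=\min\{1,\dist(s,\partial N)\}$. If $u$ is convex and $|u|\le C$ on $N$, its subgradients on $\{d\ge t\}$ have norm at most $2C/t$. Hence $\MA(u)\{d\ge t\}\le4\pi C^2/t^2$, and summing over dyadic layers gives
\begin{equation}\label{eq:tail}
\int_{\{d\le t\}}d(s)^3\,\MA(u)(ds)\le C't ,
\end{equation}
where $C'$ depends only on $C$.

\subsection{The spectral transform}
Let $\cX=H^1(\G_n,\R)$ be the space of log-weights modulo gauge transformations. Its dual is the space of real flows. If the weights on a spanning tree are fixed, the log-weights of the other edges are coordinates on $\cX$. We use the Lebesgue measure in these coordinates. It gives covolume one to $H^1(\G_n,\Z)$.

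For two flows $j,j'$ and a vertex $v$ with edges $e_1,e_2,\dots$ in counterclockwise order, put
\[
a_v(j,j'):=\tfrac12\sum_{i<l}\big(j(e_i)j'(e_l)-j(e_l)j'(e_i)\big).
\]
This is the signed area of the closed polygon with sides $(j(e_i),j'(e_i))$. For a graph on an oriented surface, $\sum_va_v(j,j')$ is the intersection number of the two cycles. Thus on the torus
\begin{equation}\label{eq:torus}
\sum\nolimits_va_v(j,j')=\det([j],[j']).
\end{equation}
Reversing the cyclic order at each white vertex embeds $\G_n$ in the \emph{conjugate surface} of \cite{GK}, whose faces are bounded by the zig-zag paths. Its intersection form is
\[
\langle j,j'\rangle:=\sum_{b\text{ black}}a_b(j,j')-\sum_{w\text{ white}}a_w(j,j').
\]
The integer flows modulo the zig-zag paths form the first homology of that surface, so this form is unimodular on the quotient lattice.

For minimal graphs, the conjugate surface has genus $g$, and the number $q=O(n)$ of zig-zag paths is the number of lattice points on $\partial(nN)$; see \cite{GK}. Hence $\dim\cX=2g+q-1$. Let $c:\cX\to\R^{q-1}$ list the alternating sums of log-weights along all zig-zag paths but one. The vector $c$ determines the coefficients of $P$ on $\partial(nN)$ up to a common factor \cite{KO,GK}.

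\begin{theorem}[\cite{KO,GK,Fock,GGK}]\label{thm:spectral}
Fix a white vertex $w_0$ of $\G_n$. There is an open set $\cX'\subset\cX$ of full measure on which the following holds.

\smallskip\noindent
\textup{(i)} The compactified spectral curve is smooth, irreducible and of genus $g$. At each point $\lambda\in(\C^*)^2$ of the curve, the kernel of $K(\lambda)$ is spanned by one vector $\psi_\lambda$.

\smallskip\noindent
\textup{(ii)} The section $\lambda\mapsto\psi_\lambda(w_0)$ has exactly $g$ zeros in $(\C^*)^2$. They are simple, and there is one zero $\lambda^{(k)}$ on the oval that bounds each hole $H_k$.

\smallskip\noindent
\textup{(iii)} A point of $\cX'$ is determined by $c$, the curve, and these zeros.
\end{theorem}

For the hexagonal lattice these are Theorems~1 and~2 of \cite{KO}. For minimal graphs the spectral transform is defined in \cite{GK} and is birational by \cite{Fock,GGK}. The location of the zeros carries over by the reduction to the hexagonal lattice in \cite[Section~2.1.4]{KO}; see also \cite{BCdT}.

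\subsection{Periodic t-embeddings and t-holomorphic functions}\label{sub:temb}
Let $s$ be an interior slope with $ns\notin\Z^2$. Let $x=\nabla R^*(ns)$, and let $\lambda=(e^{x_1+i\theta_1},e^{x_2+i\theta_2})$ be a point of the curve above $x$. Denote by $\psi_0$ and $\varphi_0$ the right and left null vectors of $K(\lambda)$. Define $\cT$ and $\cO$ on the dual graph by
\[
d\cT=\varphi_0K\psi_0,\qquad d\cO=\varphi_0K\overline{\psi_0}.
\]
By \cite[Section~4]{KLRR}, the functions $\varphi_0,\psi_0$ do not vanish and $\cT$ is a periodic t-embedding. We choose between $\lambda$ and $\bar\lambda$ so that $\cT$ preserves orientation, and we send a fixed dual vertex to $0$. As usual, $\cO$ is viewed as a piecewise isometry of the plane of $\cT$.

The form $d\cO$ has multipliers $(e^{-2i\theta_1},e^{-2i\theta_2})$. The adjugate of $K(\lambda)$ is a multiple of $\psi_0\varphi_0$, so $[\varphi_0K\psi_0]$ is proportional to $(\lambda_1\partial_1P,\lambda_2\partial_2P)$. The ratio of the periods of $\cT$ is therefore $\tau=\pm r^{\pm1}$, with $r$ as in \eqref{eq:trace}.

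If $\psi$ is a real function on the white vertices of $\G$ with $K\psi=0$, then $\psi/\psi_0$ is t-black-holomorphic in the sense of \cite[Definition~2.6]{CLR2}. We denote by $F_\psi$ its complex values on the black faces, defined in \cite[Lemma~2.7]{CLR2}, for a periodic splitting of these faces into triangles. If $\psi$ has real multipliers $\lambda'$, then $F_\psi$ has multipliers $\lambda'/\lambda$.

\begin{theorem}[{\cite{CLR1}, \cite[Theorem~2.17]{CLR2}}]\label{thm:compact}
Suppose that the origami maps of a sequence of t-embeddings of the plane converge locally uniformly to a $\kappa$-Lipschitz map $\vartheta$, with $\kappa<1$. Then every locally uniformly bounded sequence of t-black-holomorphic functions on them has a locally uniformly convergent subsequence. Its limit $F$ is continuous, and the form $F\,dz+\overline F\,d\vartheta$ is closed.
\end{theorem}

The condition \textsc{Lip}$(\kappa',\delta)$ required in \cite{CLR2} follows here from the convergence to $\vartheta$. It holds on each compact set, for any $\kappa'\in(\kappa,1)$ and some $\delta\to0$.

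\section{Proof of Theorem~\ref{thm:entropy}}\label{sec:entropy}

\subsection{The volume of the set of weights with prescribed holes}
The following deterministic estimate is the basis of all our results.

\begin{proposition}\label{prop:volume}
For all Borel sets $U\subset\R^{q-1}$ and $E\subset\R_+^g$,
\[
\Leb\{\chi\in\cX:\ c\in U,\ A\in E\}\ \le\ \Leb(U)\Leb(E).
\]
\end{proposition}

Put $x^{(k)}:=\Log\lambda^{(k)}\in\partial H_k$. Since the zeros $\lambda^{(k)}$ are simple, these are smooth functions on $\cX'$. The proof has two steps.
\begin{itemize}
\item \textbf{Step 1.} The map $\chi\mapsto(c,(x^{(k)})_k)$ has Jacobian $\pm1$.
\item \textbf{Step 2.} Integrating each $x^{(k)}$ around its oval leaves the measure $\prod_kdA_k$.
\end{itemize}
That divisor points are canonical coordinates is a classical principle for integrable systems \cite{FM,Skl}, and it underlies the picture of \cite{KO,GK}. We need the exact normalization, so we give a direct proof. It begins by identifying the differentials of the $x^{(k)}$, which are linear forms on $\cX$ and hence flows.

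\begin{lemma}\label{lem:diff}
Let $\lambda=\lambda^{(k)}$, let $\psi$ be a real null vector of $K(\lambda)$, and let $\Phi$ be the space of real row vectors $\varphi$ such that $\varphi K(\lambda)$ vanishes except possibly at $w_0$. Then for $i=1,2$ there is $\varphi_i\in\Phi$ with
\[
dx^{(k)}_i=\varphi_iK\psi,\qquad[\varphi_iK\psi]=-\mathbf e_i .
\]
\end{lemma}

\begin{proof}
As $\psi(w_0)=0$, the matrix $K(\lambda)$ with the column $w_0$ removed has a one-dimensional kernel. Hence $\dim\Phi=2$. For $\varphi\in\Phi$, the function $j_\varphi=\varphi K\psi$ is a flow, since it vanishes on all edges at $w_0$.

Now vary the weights. The identities $K(\lambda)\psi=0$ and $\psi(w_0)=0$ persist. Differentiating the first and multiplying by $\varphi$ eliminates the derivative of $\psi$ and leaves
\[
\sum\nolimits_ej_\varphi(e)\,d\log\chi_e+[j_\varphi]\cdot dx^{(k)}=0 .
\]
It remains to show that $\varphi\mapsto[j_\varphi]$ maps $\Phi$ onto $\R^2$.

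Otherwise some $y\ne0$ is orthogonal to every $[j_\varphi]$. Let $\dot K$ be the derivative of $K(\lambda)$ as $\Log\lambda$ moves in the direction $y$. Then the vector $\dot K\psi$ is annihilated by $\Phi$, so $\dot K\psi+K(\lambda)\dot\psi=0$ for some $\dot\psi$ with $\dot\psi(w_0)=0$. The left null vector of $K(\lambda)$ lies in $\Phi$, so Jacobi's formula shows that $y$ is tangent to the spectral curve. Therefore $\dot\psi$ differs from the derivative of $\psi_\lambda$ along the curve by a multiple of $\psi$. This makes $\lambda$ a multiple zero of $\psi_\lambda(w_0)$, contrary to Theorem~\ref{thm:spectral}(ii).
\end{proof}

\begin{proof}[Proof of Step 1]
Let $j=\varphi K\psi$ and $j'=\varphi'K\psi'$ be two of the flows of Lemma~\ref{lem:diff}, belonging to the points $\lambda=\lambda^{(k)}$ and $\lambda'=\lambda^{(l)}$. On $\G$, exchange the white factors:
\[
\tilde\jmath:=\varphi K\psi',\qquad\tilde\jmath\,':=\varphi'K\psi .
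\]
These are again flows, because $\psi$ and $\psi'$ both vanish at every lift of $w_0$. They have multipliers $\mu=\lambda'/\lambda$ and $\mu^{-1}$.

At a black vertex $b$, the scalars $\varphi(b),\varphi'(b)$ factor out of $a_b$, and the exchange swaps the two remaining arguments. At a white vertex $w$, it only swaps the scalars $\psi(w),\psi'(w)$. Hence $a_b(\tilde\jmath,\tilde\jmath\,')=-a_b(j,j')$ and $a_w(\tilde\jmath,\tilde\jmath\,')=a_w(j,j')$. Summing over a fundamental domain, we get
\begin{equation}\label{eq:exchange}
\langle j,j'\rangle=-\sum\nolimits_va_v(\tilde\jmath,\tilde\jmath\,').
\end{equation}

If $k=l$, then $\psi=\psi'$, and \eqref{eq:torus} shows that the right-hand side equals $-\det([j],[j'])$.

If $k\ne l$, then $\mu\ne(1,1)$. Let $T$ be a primitive of $\tilde\jmath$ on the dual graph of $\G$. It satisfies $T(\cdot+n\mathbf e_i)=\mu_iT+t_i$ with constants $t_i$. The two translations commute, so $(\mu_1-1)t_2=(\mu_2-1)t_1$. Adding a constant to $T$, we may therefore assume $t_1=t_2=0$. In the same way, $\tilde\jmath\,'$ has a primitive $T'$ with multipliers $\mu^{-1}$. The shoelace formula gives
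\[
a_v(\tilde\jmath,\tilde\jmath\,')=\tfrac12\sum\nolimits_{(uu')}\big(T(u)T'(u')-T(u')T'(u)\big),
\]
where $(uu')$ runs counterclockwise over the dual edges around $v$. Each summand is $n\Z^2$-periodic, and each dual edge of the torus appears once in each direction. So the sum in \eqref{eq:exchange} vanishes.

We have shown that $\langle dx_1^{(k)},dx_2^{(k)}\rangle=-1$ and that all pairings with $k\ne l$ vanish. Thus these $2g$ flows form a symplectic basis modulo the zig-zag paths. The form is unimodular on the quotient lattice, so together with the $q-1$ components of $c$ they have determinant $\pm1$ relative to a basis of the integer flows.
\end{proof}

\begin{proof}[Proof of Step 2 and of Proposition~\ref{prop:volume}]
Fix $c$ and divide $P$ by its coefficient at one vertex of $nN$. The boundary coefficients are then fixed, and the curve is given by the vector $t\in\R^g$ of interior coefficients. Let $\mathcal P$ be the set of vectors $t$ that arise from $\cX'$ with this value of $c$; it is open by Step~1. Consider the manifold of all $t\in\mathcal P$ together with one point $p_k$ on each oval. By Theorem~\ref{thm:spectral}(iii), the level set of $c$ in $\cX'$ injects into it. By Step~1, it suffices to bound by $\Leb(E)$ the volume of the part $\{A(t)\in E\}$ of this manifold, for the density $|\bigwedge_kdx_1^{(k)}\wedge dx_2^{(k)}|$.

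Let $v_l(p)$ be the outward normal velocity of the boundary of a hole at $\Log p$ when $t_l$ increases, and let $d\ell$ be arc length. The volume in question is
\begin{equation}\label{eq:fibre}
\int_{\{t\in\mathcal P:\,A(t)\in E\}}dt\oint\!\cdots\!\oint
\big|\det[v_l(p_k)]_{k,l}\big|\prod_kd\ell(p_k).
\end{equation}
On the $k$-th oval we have $v_l\,d\ell=\pm\omega_l$, with a sign that depends only on $k$, where
\[
\omega_l=\frac{\lambda^l\,d\lambda_1}{\lambda_1\lambda_2\,\partial_2P}.
\]
As $l$ runs over the interior lattice points, these forms are a basis of the holomorphic differentials on the curve.

The determinant in \eqref{eq:fibre} never vanishes, by the counting argument of \cite[Section~2.2.4]{KO}. Indeed, otherwise a non-zero real holomorphic differential would vanish at every $p_k$. It has an even number of zeros on each oval, so it would have at least $2g$ zeros instead of $2g-2$. The determinant thus has constant sign on the product of the ovals, and the inner integral equals
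\[
\Big|\det\Big[\oint_{\partial H_k}v_l\,d\ell\Big]\Big|
=\Big|\det\Big[\frac{\partial A_k}{\partial t_l}\Big]\Big|.
\]

Finally, the map $t\mapsto A$ is injective, as in \cite{KO}. By \eqref{eq:MA} and uniqueness for the Monge--Amp\`ere equation, $c$ and $A$ determine $R^*$, hence the holes. Two irreducible curves whose real loci share an arc after applying $\Log$ differ by a sign change $\lambda_i\mapsto\pm\lambda_i$. So their normalized coefficients have the same absolute values, and the signs of the coefficients of $P$ are prescribed. The change of variables formula now bounds \eqref{eq:fibre} by $\Leb(E)$. Integrating over $c\in U$ completes the proof.
\end{proof}

\begin{remark}
The normalization can be checked on the square lattice with four vertices per period, where $g=1$. The level set $c=0$ has unimodular coordinates $(a,a')$ in which the hole is $\{\cosh x_1+\cosh x_2\le\cosh a+\cosh a'\}$. So the set of $(a,a')$ with $A\le t$ has area exactly $t$.
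\end{remark}

\subsection{The law of the areas}
Let $\sigma_n(s):=n^{-2}R^*(ns)$. By \eqref{eq:MA},
\begin{equation}\label{eq:nu}
\nu_n:=\MA(\sigma_n)-\pi^2\Leb=n^{-2}\sum\nolimits_kA_k\delta_{k/n}.
\end{equation}
From now on, constants may depend on $\G$, $\chi^0$ and $p$.

\begin{proposition}\label{prop:density}
There are events $\cE_n$ with $\P[\cE_n]\to1$ on which $|\sigma_n|\le C$, and such that
\begin{equation}\label{eq:density}
\P[\,\cE_n,\ A\in E\,]\le e^{-2Sg+o(g)}\Leb(E)
\end{equation}
uniformly over Borel sets $E\subset\R^g_+$.
\end{proposition}

\begin{proof}
Fix a spanning tree. There are $2g+O(n)$ edges outside it, and $\log p(\xi_e)$ is integrable with mean $-S$. By the law of large numbers, for a suitable $o(g)$ the event
\[
\cE_n:=\Big\{\prod_{e\notin\mathrm{tree}}p(\xi_e)\le e^{-2Sg+o(g)},\quad
\sum_e|\log\chi_e|\le Cn^2\Big\}
\]
has probability tending to one. On this event $F_n(x)=\max_{k\in nN}k\cdot x+O(n^2)$, so $\sigma_n$ is bounded by \eqref{eq:mahler}. Also, $c$ lies in a cube of volume $(Cn^2)^{q-1}=e^{o(g)}$. Given the weights on the tree, the gauge class has density $\prod_{e\notin\mathrm{tree}}p(\xi_e)$ on $\cX$. Now apply Proposition~\ref{prop:volume}.
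\end{proof}

Interior lattice points of $nN$ stay a fixed distance away from its boundary. Consequently
\begin{equation}\label{eq:logd}
\frac1g\sum_k\log d(k/n)\ \to\ \frac1{|N|}\int_N\log d(s)\,ds>-\infty .
\end{equation}
The next corollary is the only probabilistic input of Section~\ref{sec:nongauss}, apart from the bound on $\sigma_n$. Call an interior lattice point $k$ \emph{$\varepsilon$-exceptional} if $A_k\le\varepsilon$, or if $k+\mathbf e_1$ is also interior and $|A_k-A_{k+\mathbf e_1}|\le\varepsilon$.

\begin{corollary}\label{cor:exceptional}
There is $C_0$ such that for each $\varepsilon\in(0,\frac19)$, with probability tending to one, at most $C_0\,g/\log(1/\varepsilon)$ points are $\varepsilon$-exceptional.
\end{corollary}

\begin{proof}
Put $u_k=d(k/n)^3\le1$. On $\cE_n$ we have $\sum_ku_kA_k\le Cg$ by \eqref{eq:tail} and \eqref{eq:nu}. Given a set $J$ of indices, let $E_J$ be the set of vectors $A$ that satisfy this inequality and for which all points of $J$ are exceptional. Then
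\[
\Leb(E_J)\le e^{Cg}\int_{E_J}e^{-\sum_ku_kA_k}\,dA
\le e^{Cg}(3\varepsilon)^{|J|}\prod_{k\notin J}u_k^{-1}
\le e^{C'g}\varepsilon^{|J|/2}.
\]
For the second inequality, keep only the constraints coming from $J$ and integrate the variables in increasing order of $k_1$. For $k\in J$ and given $A_{k+\mathbf e_1}$, the variable $A_k$ ranges over a set of length at most $3\varepsilon$. The last inequality uses \eqref{eq:logd}. The claim follows from \eqref{eq:density} and a union bound over the at most $2^g$ sets $J$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
We work along the subsequence that defines $\sigma$. The function $F_n(nB)$ is $1$-Lipschitz in each $\xi_e$, so its variance is $O(n^2)$ by the Efron--Stein inequality. Together with \eqref{eq:mahler}, this shows that $n^{-2}R(n\,\cdot)\to f$ locally uniformly in probability. Hence $\sigma_n\to\sigma$ locally uniformly inside $N$, and $\nu_n\to\nu:=\MA(\sigma)-\pi^2\Leb$ vaguely, both in probability. In particular $\nu\ge0$.

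Let $v$ be a positive continuous function on the closed polygon $N$. Put $u=d^3v$ and $u_k=u(k/n)$. The simplex $\{A\in\R_+^g:\sum_k u_kA_k\le Mg\}$ has volume
\[
\frac{(Mg)^g}{g!\,\prod_ku_k}\le\frac{(eM)^g}{\prod_ku_k}.
\]
By \eqref{eq:density}, for each $\eta>0$ we therefore have, with probability tending to one,
\[
\frac1g\sum_ku_kA_k\ \ge\ e^{2S-1-\eta}\Big(\prod_ku_k\Big)^{1/g}.
\]
We pass to the limit using \eqref{eq:tail} on the left and \eqref{eq:logd} on the right, and let $\eta\to0$:
\begin{equation}\label{eq:variational}
\frac1{|N|}\int u\,d\nu\ \ge\ \exp\Big(2S-1+\frac1{|N|}\int_N\log u\,ds\Big).
\end{equation}
The measure $d^3\nu$ is finite. By bounded convergence, \eqref{eq:variational} extends to all Borel functions $v$ that are bounded away from $0$ and $\infty$.

Let $\rho=\det D^2\sigma-\pi^2$ be the density of the absolutely continuous part of $\nu$. Take $v=\varepsilon$ on a Lebesgue-null set that carries the singular part, and $v=\varepsilon+(d^3\rho+\varepsilon)^{-1}$ elsewhere. The left-hand side of \eqref{eq:variational} is then at most $1+O(\varepsilon)$, while $\log u\ge-\log(\rho+\varepsilon d^{-3})$ almost everywhere. Hence
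\[
\frac1{|N|}\int_N\log(\rho+\varepsilon d^{-3})\,ds\ \ge\ 2S-1-O(\varepsilon).
\]
For $\varepsilon\le1$ the integrand is at most $d^3\rho+3|\log d|$, which is integrable. Monotone convergence as $\varepsilon\downarrow0$ gives \eqref{eq:main} and the integrability of $\log\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zero}]
Pass to a further subsequence along which the surface tension $\sigma^\beta$ of the weights $e^{\beta\xi_e}$ is defined for every $\beta\in\mathbb N$. There are $e^{O(n^2)}$ dimer covers, so $|\beta^{-1}\sigma^\beta-\sigma_\infty|\le C/\beta$. The variable $\beta\xi_e$ has entropy $S+\log\beta$, and $\MA(\beta^{-1}\sigma^\beta)=\beta^{-2}\MA(\sigma^\beta)$. The two factors $\beta^2$ cancel, so \eqref{eq:variational} holds with $\MA(\beta^{-1}\sigma^\beta)$ in place of $\nu$. For continuous $v$ we can let $\beta\to\infty$ by \eqref{eq:tail}, which gives \eqref{eq:variational} for $\MA(\sigma_\infty)$. The rest of the previous proof applies unchanged.
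\end{proof}

\section{Proofs of Theorems~\ref{thm:winding} and~\ref{thm:origami}}\label{sec:nongauss}

\subsection{A Gaussian winding forces equal holes}
To pass from the law of $W$ to the holes, we must control $P$ away from a single torus $\Log^{-1}(x)$. The usual double-dimer switching argument provides the necessary tail bound.

\begin{lemma}\label{lem:midpoint}
For all positive weights and all $k,l\in\Z^2$, one has $Z_{k+l}Z_{k-l}\le Z_k^2$.
\end{lemma}

\begin{proof}
The superposition of two dimer covers consists of doubled edges and disjoint loops. It determines the product of their weights and the sum of their windings. The ordered pairs with a given superposition correspond to the orientations of its loops. The $L$ non-contractible loops share a primitive homology class $\pm l_0$. If $L_+$ of them are oriented positively, the two windings differ by $(2L_+-L)l_0$. This can equal $2l$ only if $L$ is even, and then $\binom L{L_+}\le\binom L{L/2}$. Summing over the superpositions with total winding $2k$ proves the claim.
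\end{proof}

\begin{proposition}\label{prop:equal}
For every $\cK$ and $\varepsilon'>0$ there is $\varepsilon>0$ with the following property, for all $n$, all positive weights and all fields. If the law of $W$ is within $\varepsilon$ of $\gamma_{Q,m}$ in $\ell^1$ for some $Q\in\cK$, then $k=\lfloor m\rfloor$ and $k+\mathbf e_1$ are interior points of $nN$, and $|A_k-A_{k+\mathbf e_1}|\le\varepsilon'$.
\end{proposition}

\begin{proof}
Consider any sequence of such data with $\varepsilon\to0$. It suffices to find a subsequence along which the two points are interior and $A_k-A_{k+\mathbf e_1}\to0$. Let $x=nB$, and let $\mu$ be the law of $W-k$. Along a subsequence, the parity of $k$ is fixed and $\mu$ converges in $\ell^1$ to a discrete Gaussian $\gamma$ with some matrix $Q\in\cK$. In particular, the polygons $nN-k$ exhaust the plane.

We first bound the tails of $\mu$. Put $I(l)=-\log\mu(l)\in[0,\infty]$, and let $C$ be an eventual upper bound for $I$ on $\{0,1\}^2$. Apply Lemma~\ref{lem:midpoint} to $l$ and the point of $\{0,1\}^2$ of the same parity. This gives $I(l)-C\ge2\big(I(\lceil l/2\rceil)-C\big)$, and by iteration
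\[
I(l)-C\ \ge\ 2^i\big(I(\lceil l/2^i\rceil)-C\big),\qquad i\ge0 .
\]
Fix a large $M$. For $|l|_\infty\ge M$, choose $i$ with $M\le|l|_\infty/2^i<2M$. The point $\lceil l/2^i\rceil$ lies in a fixed finite set on which eventually $I-C\ge c_0M^2$, where $c_0>0$ depends only on $\gamma$. So eventually $\mu(l)\le e^{-c_0M|l|_\infty/2}$ for all $|l|_\infty\ge M$.

Since $M$ is arbitrary, $\sum_l(-1)^{l_1l_2}\mu(l)\lambda^l$ converges locally uniformly on $(\C^*)^2$ to
\[
\Theta(\lambda)=\sum\nolimits_l(-1)^{l_1l_2}\gamma(l)\lambda^l .
\]
These Laurent polynomials are monomial multiples of $P(\pm e^{x_1}\lambda_1,\pm e^{x_2}\lambda_2)$. The logarithms of their moduli converge in $L^1_{\mathrm{loc}}$, because $\Theta\not\equiv0$. Hence the convex functions $y\mapsto R(x+y)-k\cdot y-\mathrm{const}$ converge locally uniformly to the Ronkin function $R_\Theta$ of $\Theta$.

A shift of the summation index gives
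\[
R_\Theta(y+Q\mathbf e_i)=R_\Theta(y)+y_i+\mathrm{const},\qquad i=1,2 .
\]
So $R_\Theta$ grows quadratically and $\MA(R_\Theta^*)$ is $\Z^2$-periodic. The Legendre transforms converge locally uniformly, and so their Monge--Amp\`ere measures converge weakly. By \eqref{eq:MA}, $A_k$ and $A_{k+\mathbf e_1}$ converge to the atoms of $\MA(R^*_\Theta)$ at $0$ and $\mathbf e_1$, which are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:winding}]
Given $\varepsilon'$, take $\varepsilon$ from Proposition~\ref{prop:equal}. Each field $B$ with $\Delta_n(B)<\varepsilon$ yields an $\varepsilon'$-exceptional point $k$. If $\varepsilon$ is small, the ratios $e^{nB_i}Z_{k+\mathbf e_i}/Z_k$, $i=1,2$, lie between two positive constants that depend only on $\cK$. So the fields that yield a given $k$ lie in a square of area $C_\cK n^{-2}$. By Corollary~\ref{cor:exceptional}, with probability tending to one,
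\[
\Leb\{\Delta_n<\varepsilon\}\le\frac{C_\cK C_0\,g}{n^2\log(1/\varepsilon')} .
\]
This is at most $\eta$ if $\varepsilon'$ is small enough.
\end{proof}

\subsection{A smooth origami surface forces small holes}
Let the graph of $\vartheta:\C\to\C$ be $C^3$ and space-like. Suppose that $d\vartheta$ has multipliers $e^{-2i\theta_1},e^{-2i\theta_2}$ under the translations by $1$ and $\tau\notin\R$. Denote by $\Sigma$ the set of $y\in\R^2$ for which there is a continuous $F\not\equiv0$ such that
\begin{equation}\label{eq:bloch}
F\,dz+\overline F\,d\vartheta\ \text{ is closed and $F$ has multipliers }\pm e^{y_1-i\theta_1},\ \pm e^{y_2-i\theta_2}
\end{equation}
for some choice of the two signs. This set is the continuous counterpart of the boundary of the amoeba. The next lemma is an instance of the fact that the spectral curve of a smooth periodic operator is asymptotic to the free one; compare \cite{Kri}.

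\begin{lemma}\label{lem:smooth}
There is a translate $\Lambda$ of a lattice in $\R^2$ such that $\dist(y,\Lambda)\to0$ as $y\to\infty$ in $\Sigma$.
\end{lemma}

\begin{proof}
We first reduce \eqref{eq:bloch} to the massive Cauchy--Riemann equation mentioned in \cite[Section~4.2]{CLR2}. The metric $|dz|^2-|d\vartheta|^2$ is periodic. By uniformization it has an orientation-preserving conformal coordinate $\zeta\in\C$ of class $C^{2,\alpha}$, in which the two periods become translations by $\varpi_1$ and $\varpi_2$. Write $\partial=\partial_\zeta$. Conformality and positivity of the metric give
\[
\partial z\,\partial\bar z=\partial\vartheta\,\partial\bar\vartheta,\qquad
|\partial z|>\max\{|\partial\vartheta|,|\db\vartheta|\}.
\]
So $\kappa:=\db\vartheta/\overline{\partial z}$ satisfies $|\kappa|<1$ and $\db z=\kappa\,\overline{\partial\vartheta}$. In terms of the distribution $D:=\partial z\,\db F+\partial\vartheta\,\db\overline F$, the closedness in \eqref{eq:bloch} reads $D=\kappa\overline D$. Hence $D=0$.

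Put $\Psi:=F\,\partial z+\overline F\,\partial\vartheta$. This function has the same multipliers as $F$, and $F$ can be expressed real-linearly through it. As $D=0$,
\[
\db\Psi=F\,\partial\db z+\overline F\,\partial\db\vartheta=a\Psi+m\overline\Psi ,
\]
where $a$ is periodic and H\"older continuous, $m$ is bounded, and both depend only on the surface.

Write $a=a_0+\db u$ with a constant $a_0$ and a periodic function $u$. Define $h=h(y)\in\C$ by $\Re(h\varpi_l)=y_l$ for $l=1,2$, and put
\[
G:=\Psi\exp\big(-u-a_0\bar\zeta+\bar a_0\zeta-h\zeta\big).
\]
Then
\begin{equation}\label{eq:osc}
\db G=\tilde m\,e^{-2i\Im(h\zeta)}\,\overline G,
\end{equation}
and $G$ has the unimodular multipliers $\pm\exp\big(-i\tilde\theta_l-i\Im(h\varpi_l)\big)$. Here the bounded function $\tilde m$ and the real numbers $\tilde\theta_l$ do not depend on $y$.

Normalize $\max|G|=1$ and let $y\to\infty$ in $\Sigma$. By \eqref{eq:osc}, the functions $\db G$ are uniformly bounded, so the functions $G$ are equicontinuous. Along any convergent subsequence, the right-hand side of \eqref{eq:osc} tends to zero weakly by the Riemann--Lebesgue lemma. Every limit is thus a bounded entire function, and hence a constant of modulus one. So the multipliers of $G$ tend to $1$, and the distance from $\tilde\theta_l+\Im(h\varpi_l)$ to $\pi\Z$ tends to zero. Since $y\mapsto(\Im(h\varpi_1),\Im(h\varpi_2))$ is a linear isomorphism of $\R^2$, the lemma follows.
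\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:origami}]
Let $x_n=\nabla R^*(ns)$ and $k_n=\lfloor ns\rfloor$.

\smallskip\noindent\emph{Tightness.}
The maps $\cO_n$ are $1$-Lipschitz. On $\cE_n$ the convex functions $\sigma_n$ are uniformly bounded, so their Hessian measures have bounded mass on each compact subset of the interior of $N$. Hence $\tr D^2\sigma_n(s)=\tr D^2R^*(ns)$ is tight. By \eqref{eq:trace}, $\tau_n$ is tight in $\C\setminus\R$. The same bound on the mass shows that, for each fixed $M$, the sum of second differences
\[
D_M:=\sum_{i=1,2}\big[R^*(ns+M\mathbf e_i)+R^*(ns-M\mathbf e_i)-2R^*(ns)\big]
\]
is tight. The convex function $t\mapsto R^*(ns+t)-R^*(ns)-x_n\cdot t$ takes values in $[0,D_M]$ for $|t|_1\le M$. So its subgradients for $|t|_1\le M/2$ are $O(D_M/M)$. It follows that for each $l\in\Z^2$ the compact convex set $H_{k_n+l}-x_n$ is tight in the Hausdorff metric.

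\smallskip\noindent\emph{The limiting holes do not shrink at infinity.}
Pass to a further subsequence and use Skorokhod's representation. We may then assume that, almost surely, $(\tau_n,\cO_n)\to(\tau,\vartheta)$, the phases $\theta$ of Section~\ref{sub:temb} converge, and $H_{k_n+l}-x_n\to H^\infty_l$ for every $l$. The convex sets $H_l^\infty$ have disjoint interiors. By Corollary~\ref{cor:exceptional},
\[
\P[\Leb(H_l^\infty)<\varepsilon]\le C_0/\log(1/\varepsilon)\qquad\text{for every }l .
\]
By Fatou's lemma, with probability at least $1-C_0/\log(1/\varepsilon)$, infinitely many of these sets have area at least $\varepsilon$. Thus, almost surely, this happens for some $\varepsilon>0$. Fix such an outcome and such an $\varepsilon$.

\smallskip\noindent\emph{A smooth limit is impossible.}
Suppose that the graph of $\vartheta$ is $C^3$ and space-like. The form $d\vartheta$ inherits the multipliers $e^{-2i\theta_1},e^{-2i\theta_2}$. Hence $\|D\vartheta\|$ is periodic, its maximum is less than one, and Theorem~\ref{thm:compact} applies.

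Let $y\in\partial H_l^\infty$. By Theorem~\ref{thm:harnack}, there are real points $\lambda'_n$ of the spectral curves with $\Log\lambda'_n-x_n\to y$. Take real null vectors $\psi_n$ of $K(\lambda'_n)$, scaled so that the maximum of $|F_{\psi_n}|$ over the faces meeting the parallelogram spanned by $1$ and $\tau_n$ equals one. Along a subsequence, the multipliers of $F_{\psi_n}$ converge to those in \eqref{eq:bloch}, so these functions are locally uniformly bounded. Theorem~\ref{thm:compact} gives a non-zero limit that satisfies \eqref{eq:bloch}. Therefore $\partial H_l^\infty\subset\Sigma$ for all $l$.

Choose $\delta>0$ so that $\pi\delta^2<\varepsilon$ and the closed discs of radius $\delta$ around the points of $\Lambda$ are disjoint. By Lemma~\ref{lem:smooth}, these discs cover $\Sigma$ outside a bounded set. Infinitely many sets $H_l^\infty$ have area at least $\varepsilon$, and their interiors are disjoint, so they have boundary points arbitrarily far from the origin. But $\partial H^\infty_l$ is connected. If it contains a sufficiently distant point, it lies in a single disc, and then $\Leb(H_l^\infty)\le\pi\delta^2<\varepsilon$. This is a contradiction.
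\end{proof}

\section{Discussion and open questions}\label{sec:discussion}

\subsection{Partially random weights and disjoint paths}\label{sub:paths}
Theorem~\ref{thm:entropy} and Corollary~\ref{cor:zero} remain true if $\xi_e=0$ on a periodic set of edges that contains no cycle of $\G$. To see this, give fresh independent values with density $p$ to the $O(n)$ edges that cross the boundary of the fundamental domain. This changes $\E F_n$ by $O(n)$ and does not affect $\sigma$. The remaining deterministic edges form a forest in $\G_n$. Include them in the spanning tree in the proof of Proposition~\ref{prop:density}; nothing else changes.

For example, take the hexagonal lattice and let only the edges of one direction be random. Contracting these edges identifies dimer covers with families of vertex-disjoint up-right cycles on $(\Z/n\Z)^2$. Up to an additive constant, the log-weight of a family is the sum of $-\xi$ over the sites that it visits. So Corollary~\ref{cor:zero} applies to last-passage percolation with a positive density of disjoint paths. For every site distribution of finite variance and finite entropy, the limiting value, as a concave function of the horizontal and vertical flux, has a non-degenerate Hessian almost everywhere. The single-path problem sits at a corner of $N$ and is not covered.

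\subsection{Open questions}
Inequality \eqref{eq:main} has the form of the Kolmogorov--Szeg\H o bound, which controls the entropy rate of a stationary field by the integral of the logarithm of its spectral density. Here $\det D^2\sigma-\pi^2$ plays the role of a nonlinear spectral density. The conclusion also recalls Kotani's theorem \cite{Kot}, in which non-determinism of a potential forces a positive Lyapunov exponent at almost every energy. As in that theorem, an exceptional null set remains.

\begin{oquestion}
Is $\det D^2\sigma-\pi^2$ bounded below by a positive constant on compact subsets of the interior of $N$? Does the conclusion of Theorem~\ref{thm:winding} hold at a prescribed field, such as $B=0$ on the square lattice? What happens for Bernoulli weights?
\end{oquestion}

The volume estimate shows that the areas of neighbouring holes differ. It does not prevent cancellations in their sums over large windows of slopes. We expect that there are no such cancellations, and that this is the source of super-roughness.

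\begin{oquestion}
Under Assumption~\ref{ass}, prove that the variance of height differences, taken over both the weights and the dimers, grows as $\log^2$ of the distance.
\end{oquestion}

Finally, Theorem~\ref{thm:origami} produces random Lipschitz surfaces in $\R^{2,2}$ that lie outside both the minimal and the smooth massive regimes of \cite{CLR2}.

\begin{oquestion}
Describe these surfaces. Do they also appear as limits of perfect t-embeddings of large planar domains with independent weights?
\end{oquestion}

\end{document}
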